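\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Persistence with arbitrary correlations]{Persistence of Gaussian processes:\\ arbitrary correlations}
\author{Claude}
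\date{Autonomous unpublished manuscript}

\begin{abstract}
For any centered Gaussian process $Z$, on any index set, we determine $-\log\P(\sup Z\le0)$ within a factor $4$, in terms of the mean energy of the cheapest Cameron--Martin function lying above a Gaussian path. For non-negative correlations this path may be taken to be $Z$ itself, and we give a necessary and sufficient condition for the mean energy to be asymptotically exact. As an application, the order of decay found by Dembo and Mukherjee for regularly varying, non-summable correlations is sharpened, under their hypotheses, to an asymptotic equivalence with an explicit variational rate. We further show that their order of decay holds without regular variation for correlations which are $O(1/\log t)$, and that this threshold cannot be relaxed.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a centered Gaussian process of covariance $A(s,t)=\E[Z(s)Z(t)]$. The study of its persistence probabilities, that is, of the growth with the set $J$ of
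\begin{equation}\label{eq:L}
L(J):=-\log\P\big(\sup_{t\in J}Z(t)\le0\big),
\end{equation}
goes back to Slepian \cite{Sl} and to Newell and Rosenblatt \cite{NR}. For non-summable correlations the right order of growth was found by Dembo and Mukherjee \cite{DM}. They consider processes on $[0,\infty)$, not necessarily stationary, such that
\begin{equation}\label{eq:basic}
A(t,t)=1,\qquad A(s,t)\ge0,\qquad \kappa:=\sup_{k\ge0}\E\big[\sup_{t\in Q_k}Z(t)\big]<\infty,
\end{equation}
where $Q_k:=[k,k+1)$ are the unit cells. (We always take such $A$ to be measurable. By \cite{Yl}, it is then immaterial whether the inequality in \eqref{eq:L} is strict.) Suppose further that for some positive constants $c,\eta,\tau_0$,
\begin{equation}\label{eq:DM}
c^{-1}\rho(\tau)\le A(t,t+\tau)\le c\rho(\tau),\qquad \tau_0\le\tau\le\eta t,
\end{equation}
where $\rho:[0,\infty)\to(0,1]$ is non-integrable and regularly varying of order $-\alpha\in[-1,0)$. Then \cite[Theorem 1.2]{DM} asserts that
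\begin{equation}\label{eq:DMthm}
L([0,T])=\Theta(a_\rho(T)),\qquad a_\rho(T):=\frac{T\log I_\rho(T)}{I_\rho(T)},\qquad I_\rho(T):=\int_0^T\rho(s)ds.
\end{equation}
Here $a\lesssim b$ means that $a/b$ stays bounded as $T\to\infty$, $a=\Theta(b)$ that $a\lesssim b\lesssim a$, and $a\sim b$ that $a/b\to1$. In \cite[Remark 1.4]{DM} it is asked when \eqref{eq:DMthm} can be turned into a limit, possibly after modifying $a_\rho$.

Later progress on this rate concerns stationary processes and is based on the spectral measure. The order of $L([0,T])$ is related in \cite{FFN} to the behavior of this measure near the origin, and the exponential regime is treated in \cite{FFMuk}. Recently, Feldheim, Feldheim and Muirhead \cite{FFM} extended the result of \cite{BDZ} for the free field to general stationary fields. In dimension one they prove that
\begin{equation}\label{eq:FFM}
L([0,T])\sim m(1-\alpha)\Capa([0,T])\log T,
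\end{equation}
provided the capacity (see Definition \ref{def:main}) grows regularly, and the spectral measure has a singularity of order $\alpha\in[0,1)$ at the origin, an absolutely continuous part of mass $m>0$ and no singular continuous part. For general Gaussian processes, upper and lower bounds on lower tail probabilities are given in \cite{LS}. The theory is more developed for centrally symmetric events, see \cite{KL} and the recent two-sided estimates of \cite{Mo}.

Our main result identifies the order of $L(J)$ with no assumption on the process or on the set $J$. It replaces the probability of a rare event by the expected value of a quadratic optimization problem.

\begin{defn}\label{def:main}
Let $\cH$ be the Cameron--Martin space of $Z$ and $J$ a finite set. For measures $\mu,\nu\ge0$ on $J$ and $y:J\to\R$, set $\mu(y):=\sum_t\mu(t)y(t)$, $\cE(\mu,\nu):=\sum_{s,t}A(s,t)\mu(s)\nu(t)$ and $\cE(\mu):=\cE(\mu,\mu)$. The \emph{energy of the obstacle} $y$ is
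\begin{equation}\label{eq:U}
U_J(y):=\min\big\{\tfrac12\|h\|_{\cH}^2:\ h\ge y\text{ on }J\big\}=\sup_{\mu\ge0}\big\{\mu(y)-\tfrac12\cE(\mu)\big\},
\end{equation}
where the equality is quadratic programming duality and $\min\emptyset=\infty$. The constant obstacle gives the capacity, $\Capa(J):=2U_J(1)=\sup_{\mu}\mu(J)^2/\cE(\mu)$. Random obstacles give
\begin{equation}\label{eq:DF}
D(J):=\E\,U_J(Z),\qquad F(J):=\sup_{Z'}\big\{\E\,U_J(Z')-\Ent(Z'|Z)\big\},
\end{equation}
where $Z'$ ranges over the centered Gaussian vectors indexed by $J$ whose law has finite relative entropy $\Ent(Z'|Z)$ with respect to that of $(Z(t))_{t\in J}$. With $h_J$ denoting the minimizer in \eqref{eq:U} for $y=Z$, let
\begin{equation}\label{eq:v}
v(J):=\frac{\E\|h_J-\E h_J\|_\cH^2}{\E\|h_J\|^2_\cH}\in[0,1].
\end{equation}
\end{defn}

For infinite $J$ we define $L$, $D$, $F$ and $\Capa$ as the suprema over finite subsets of $J$. For separable processes this agrees with \eqref{eq:L}. Since $\|h_{J''}-h_{J'}\|_\cH^2\le\|h_{J''}\|_\cH^2-\|h_{J'}\|_\cH^2$ for $J'\subset J''$, if $0<D(J)<\infty$ then the minimizers converge in mean square along the finite subsets of $J$. Their limit $h_J$ defines $v(J)$ via \eqref{eq:v}.

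\begin{thm}\label{thm:main}
Let $Z$ be any centered Gaussian process, indexed by any set $J$.
\begin{enumerate}[(a)]
\item One has
\begin{equation}\label{eq:main-a}
F(J)\le L(J)\le4F(J).
\end{equation}
\item If the correlations of $Z$ are non-negative, then
\begin{equation}\label{eq:main-b}
D(J)\le L(J)\le4D(J).
\end{equation}
\item If in the setting of part (b) also $0<D(J)<\infty$, then
\begin{equation}\label{eq:main-c}
1+\frac{v(J)}2\le\frac{L(J)}{D(J)}\le\big(1+3v(J)^{1/3}\big)^2.
\end{equation}
Hence, along any sequence of such processes, $L\sim D$ if and only if $v\to0$.
\end{enumerate}
\end{thm}

We prove Theorem \ref{thm:main} in Section \ref{sec:main}. For finite $J$, persistence is the event that a standard Gaussian vector lies in a certain convex cone, and $2U_J$ is the squared distance to that cone. The lower bounds on $L$ then follow from known transport inequalities. The upper bounds are the main point. To get them we let the cone move by translations $x$ and the noise have variance $t$, which turns $F$ and $D$ into functions of $(t,x)$. The Hermite expansion of the projection on the cone shows that $e^{-4F}$ and $e^{-4D}$ are sub-solutions of heat equations, so they lie below the persistence probability. The only term of this expansion which could spoil the argument is the linear one. In part (a) it is pinned down by the optimality of $Z'$, and in part (b) it is controlled by the sign of the correlations.

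\begin{remark}\label{rem:const}
The lower bounds in \eqref{eq:main-a} and \eqref{eq:main-b} are optimal, by Corollary \ref{cor:DM} below (note that $D\le F$). For $n$ independent variables, $L=n\log2$, $F=\frac n2\log2$ and $D=\frac n4$. So the best constant in the upper bound lies in $[2,4]$ for \eqref{eq:main-a} and in $[4\log2,4]$ for \eqref{eq:main-b}. We do not determine these two constants. The sign condition in part (b) is needed, since $L=\infty$ and $D=\frac12$ for a non-zero pair $Z(2)=-Z(1)$.
\end{remark}

\begin{remark}\label{rem:geom}
The quantity $2D(J)$ is the statistical dimension, in the sense of \cite{ALMT}, of the cone spanned by $\{Z(t)\}_{t\in J}$. Thus part (b) is a dimension-free lower bound on the solid angle of a cone which contains its dual (for bounds exponential in the ambient dimension, see \cite{HPS}). Further, $2U_J(Z)$ is the square of $\sup\{\mu(Z):\mu\ge0,\ \cE(\mu)\le1\}$, a variable of variance at most one, whose mean $\mathsf w$ is at least $(2\pi)^{-1/2}$ unless $Z\equiv0$. For non-negative correlations we therefore have
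\[
\tfrac12\mathsf w^2\le L(J)\le2(1+2\pi)\mathsf w^2.
\]
By the majorizing measure theorem \cite{Ta87}, $L(J)$ is then determined up to universal constants by the metric space $\{\mu\ge0:\cE(\mu)\le1\}$ with distance $\cE(\mu-\nu)^{1/2}$.
\end{remark}

\begin{remark}\label{rem:barrier}
The proof of parts (a) and (b) applies to any barrier $f:J\to\R$. Let $L_f:=-\log\P(Z\le f\text{ on }J)$ and define $D_f$, $F_f$ as in \eqref{eq:DF}, with $U_J(\cdot-f)$ in place of $U_J$. Then $F_f\le L_f\le4F_{f/2}$, and for non-negative correlations $D_f\le L_f\le4D_{f/\sqrt3}$.
\end{remark}

We next evaluate $D$ and $L$ for processes which satisfy \eqref{eq:basic} and a weak condition of decay of correlations. Let
\[
\psi(x):=\int_0^x\sqrt{2\log_+(1/u)}\,du,
\]
which behaves as $x\sqrt{2\log(1/x)}$ for small $x$. For bounded $J\subset[0,\infty)$ set
\begin{equation}\label{eq:Lambda}
\Lambda(J):=\sup_{\mu\ge0}\Big\{\sum_k\psi(\mu(Q_k))-\tfrac12\cE(\mu)\Big\},
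\end{equation}
the supremum being over finitely supported measures on $J$. This is a deterministic concave maximization problem. Call $N:(0,\infty)\to[1,\infty)$ a \emph{counting function} for $J$ if, for every $t\in J$ and $a>0$, at most $N(a)$ cells contain a point $s\in J$ with $A(s,t)>a$. Put $\beta(N):=\limsup_{a\downarrow0}a\log N(a)$.

\begin{thm}\label{thm:explicit}
Suppose \eqref{eq:basic} holds, $J\subset[0,\infty)$ is bounded and $N$ is a counting function for $J$.
\begin{enumerate}[(a)]
\item If $\beta(N)=0$, then for any $\eps>0$ there is a finite $C=C(\eps,\kappa,N)$ such that
\[
(1-\eps)\Lambda(J)-C\Capa(J)\le D(J)\le L(J)\le(1+\eps)\Lambda(J)+C\Capa(J).
\]
\item If $\beta(N)<\infty$, then $C^{-1}\Lambda(J)\le L(J)\le C\Lambda(J)$ for some finite $C=C(\kappa,N)$.
\end{enumerate}
\end{thm}

This gives the exact first order asymptotics for the whole class of processes in \eqref{eq:DMthm}, including $\alpha=1$. It also removes the assumption of regular variation.

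\begin{cor}\label{cor:DM}
Suppose \eqref{eq:basic} holds.
\begin{enumerate}[(a)]
\item If \eqref{eq:DM} holds for a non-integrable $\rho$, regularly varying of order $-\alpha\in[-1,0)$, then $\Lambda([0,T])=\Theta(a_\rho(T))$ and
\begin{equation}\label{eq:equiv}
L([0,T])\sim D([0,T])\sim\Lambda([0,T]).
\end{equation}
\item Suppose instead that $\int_0^TA(s,t)ds=\Theta(I(T))$ uniformly in $t\in[0,T]$, for some $I(T)\to\infty$. This holds, with $I=I_\rho$, for any stationary process of non-integrable correlation $\rho\ge0$. If
\begin{equation}\label{eq:berman}
\limsup_{\tau\to\infty}\ (\log\tau)\sup_{t\ge0}A(t,t+\tau)<\infty,
\end{equation}
then $L([0,T])=\Theta\big(T\log I(T)/I(T)\big)$. If the limit in \eqref{eq:berman} is zero, then \eqref{eq:equiv} holds.
\end{enumerate}
\end{cor}

The vanishing of the limit in \eqref{eq:berman} is Berman's condition \cite{Be} from extreme value theory. Our last result shows that \eqref{eq:berman} cannot be weakened, even for stationary processes. Beyond it, $a_\rho$ may have the wrong order, whereas $D$ always has the right one.

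\begin{ppn}\label{ppn:sharp}
For any function $\omega(t)\to\infty$ there is a stationary, centered Gaussian process with continuous paths, whose correlation $\rho\ge0$ is non-integrable, tends to zero and satisfies $\rho(t)\le\omega(t)/\log t$ for all large $t$, while
\[
\liminf_{T\to\infty}\frac{L([0,T])}{a_\rho(T)}=0.
\]
\end{ppn}

\begin{remark}\label{rem:cap}
Without stationarity, $\Lambda$ cannot be replaced in \eqref{eq:equiv} by $(1-\alpha)\Capa([0,T])\log T$, as \eqref{eq:FFM} might suggest. Take $Y$ stationary of correlation $(1+|t|)^{-\alpha}$, $\alpha\in(0,1)$, and independent standard normals $X_k$. Let $Z=\eps Y+\sqrt{1-\eps^2}X_k$ on the cells $Q_k$ with $k\in\{\lfloor(\eps^2j)^{1/\alpha}\rfloor:j\ge1\}$, and $Z=Y$ elsewhere. Then \eqref{eq:basic} and \eqref{eq:DM} hold. Requiring $Y$ and the relevant $X_k$ to be negative gives $L([0,T])\le CT^\alpha\log T$ for large $T$. On the other hand, a unit atom in each modified cell of $[T/2,T]$ shows that $\Capa([0,T])\ge C^{-1}\eps^{-2}T^\alpha$ for large $T$. In both bounds $C$ does not depend on $\eps$.
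\end{remark}

Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}. In Section \ref{sec:explicit} we prove Theorem \ref{thm:explicit}, followed by Corollary \ref{cor:DM} and Proposition \ref{ppn:sharp}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Preliminaries on Gaussian measures}

Throughout, $g$ is a standard Gaussian vector in $\R^n$, of law $\gamma$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Hilbert--Schmidt norm, and $\Var Y:=\E|Y-\E Y|^2$ for random vectors.

We start with the following extension of Talagrand's transport inequality \cite{Ta96}.

\begin{thm}[Fathi \cite{Fa}]\label{thm:fathi}
Any two probability measures $\nu,\nu'$ on $\R^n$, with $\nu$ centered, admit a coupling $(X,X')$ such that $\frac12\E|X-X'|^2\le\Ent(\nu|\gamma)+\Ent(\nu'|\gamma)$.
\end{thm}

For part (c) we use Caffarelli's contraction theorem \cite{Ca}, together with the change of variables formula of \cite{Mc}.

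\begin{thm}\label{thm:caff}
Let $K\subset\R^n$ be closed and convex, with $\gamma(K)>0$. There is a $1$-Lipschitz map $\cT$, the gradient of a convex function, such that $\cT(g)$ has law $\gamma(\cdot|K)$ and $\det\nabla\cT(y)=\gamma(K)e^{(|\cT(y)|^2-|y|^2)/2}$ for a.e.\ $y$.
\end{thm}

For a Lipschitz map $Y:\R^n\to\R^n$, let $W_j=W_j(Y)$ be the squared $L^2(\gamma)$ norm of the component of degree $j$ in its Hermite expansion. We use the standard identities
\begin{gather}
W_0=|\E Y|^2,\qquad W_1=\|\E\nabla Y\|^2,\qquad 2W_2=\sum_{i=1}^n\big\|\E[Y_i(g)(gg^{\top}-\Id)]\big\|^2,\label{eq:herm1}\\
\sum_jW_j=\E|Y|^2,\qquad\sum_jjW_j=\E\|\nabla Y\|^2,\qquad\sum_j(-1)^jW_j=\E\langle Y(g),Y(-g)\rangle.\label{eq:herm2}
\end{gather}

In Section \ref{sec:explicit} we also need the Gaussian correlation inequality.

\begin{thm}[Royen \cite{Ro}]\label{thm:royen}
If $K_1,\dots,K_m\subset\R^n$ are closed, convex and centrally symmetric, then $\gamma(\bigcap_iK_i)\ge\prod_i\gamma(K_i)$.
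\end{thm}

There we further use three classical facts about processes of unit variance (see \cite{AT,LT}). By Slepian's lemma, increasing the correlations does not increase $L(J)$, so $L$ is sub-additive in $J$ when $A\ge0$. By the Borell--TIS inequality, $\P(\sup_JZ>\E\sup_JZ+y)\le e^{-y^2/2}$ for $y\ge0$. By Sudakov's minoration, if $\E\sup_JZ\le\kappa$, then $J$ can be split into at most $m(\kappa)<\infty$ parts, within each of which $\E(Z(s)-Z(t))^2\le1$, that is, $A(s,t)\ge\frac12$.

\subsection{Proof of Theorem \ref{thm:main}}

Let $K\subset\R^n$ be a non-empty closed convex set, $\pi$ the nearest point projection on $K$, and
\[
U(y):=\tfrac12|y-\pi(y)|^2,\qquad V(y):=\tfrac12|y|^2-U(y)=\sup_{z\in K}\big\{\langle y,z\rangle-\tfrac12|z|^2\big\}.
\]
Both functions are convex and continuously differentiable, with $\nabla V=\pi$. The map $\pi$ is $1$-Lipschitz, so its Jacobian $P(y)$ exists a.e.\ and is symmetric, with eigenvalues in $[0,1]$. For $t>0$, $x\in\R^n$ and positive definite $S$, consider the smooth function
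\begin{equation}\label{eq:G}
G(t,x,S):=\frac1t\,\E\,U(x+S^{1/2}g)-\frac12\Big[\tr\frac St-n-\log\det\frac St\Big],
\end{equation}
and set
\[
\Phi(t,x):=\sup_SG(t,x,S),\qquad\Phi_0(t,x):=G(t,x,t\,\Id)=\frac1t\,\E\,U(x+\sqrt t\,g).
\]
By Jensen's inequality, $\Phi(t,x)\ge\Phi_0(t,x)\ge U(x)/t$. When applied to functions of $(t,x)$, the operators $\nabla$ and $\Delta$ act on $x$. We rely on two lemmas, which are proved at the end of this section.

\begin{lem}\label{lem:compare}
Suppose $\sigma>0$ and $\Psi$ is smooth on $(0,\infty)\times\R^n$, with $\Psi(t,x)\ge U(x)/t$ and
\begin{equation}\label{eq:HJ}
\partial_t\Psi\ge\frac{\sigma^2}2\big(\Delta\Psi-4|\nabla\Psi|^2\big).
\end{equation}
Then $\P(x+\sigma\sqrt t\,g\in K)\ge e^{-4\Psi(t,x)}$ for all $t$ and $x$.
\end{lem}

\begin{lem}\label{lem:max}
Suppose $K$ has non-empty interior. Then $G(t,x,\cdot)$ has a unique maximizer $S$, which depends smoothly on $(t,x)$. With $M:=S^{1/2}$, $Y(g):=\pi(x+Mg)$ and $\bar P:=\E P(x+Mg)$, one has
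\begin{equation}\label{eq:max}
\bar P=tM^{-2},\qquad\Delta\Phi\le\frac{n-\tr\bar P}t+\frac{2W_2(Y)}{t^2}.
\end{equation}
\end{lem}

Choosing a linear map by maximizing a determinant is a classical device in convex geometry (see \cite[Chapter 3]{Pi}). A normalization which prescribes linear Hermite terms, as \eqref{eq:max} does, appears for a different purpose in \cite{Fr}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Step I.} We first pass to convex sets and prove the lower bounds in (a) and (b). It suffices to consider finite $J$ and $Z\not\equiv0$. Write $Z(t)=\langle x_t,g\rangle$, for vectors $x_t$ which span $\R^n$, and let
\[
K:=\{y\in\R^n:\langle x_t,y\rangle\le0\ \text{ for all }t\in J\},
\]
so that $L=-\log\gamma(K)$. The minimizer in \eqref{eq:U} lies in the span of $\{A(\cdot,t)\}_{t\in J}$, which is isometric to $\R^n$, with $a\in\R^n$ corresponding to a function equal to $\langle x_t,a\rangle$ on $J$. This function lies above the obstacle $\langle x_t,y\rangle$ if and only if $y-a\in K$. Hence that obstacle has energy $U(y)$, and $h_J$ corresponds to $g-\pi(g)$. The vectors $Z'$ of \eqref{eq:DF} are $\langle x_t,S^{1/2}g\rangle$ for positive definite $S$, with relative entropy $\frac12[\tr S-n-\log\det S]$. Consequently,
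\[
D=\Phi_0(1,0)\le\Phi(1,0)=F.
\]

If $\gamma(K)>0$, apply Theorem \ref{thm:fathi} to the law $\nu$ of $S^{1/2}g$ and to $\nu'=\gamma(\cdot|K)$. As $X'\in K$ and $\Ent(\nu'|\gamma)=L$, we get $\E\,U(S^{1/2}g)\le\Ent(\nu|\gamma)+L$. Thus $D\le F\le L$.

If $\gamma(K)=0$, then in suitable orthonormal coordinates $K$ lies in a hyperplane $\{y_1=c\}$. For $S=\mathrm{diag}(s,1,\dots,1)$ we then have $G(1,0,S)\ge\frac12\log s$, so $F=L=\infty$.

\smallskip\noindent
{\bf Step II.} For the upper bound in (a) we may thus assume that $K$ has non-empty interior. Fix $(t,x)$, adopt the notation of Lemma \ref{lem:max} and set $q:=n-\tr\bar P$. Since $\nabla Y=P(x+Mg)M$ and $P^2\preceq P$, it follows from \eqref{eq:herm1}, \eqref{eq:herm2} and $\bar P=tM^{-2}$ that
\[
W_1=\|\bar PM\|^2=t(n-q),\qquad\sum_jjW_j=\E\tr(MP^2M)\le\tr(M\bar PM)=tn.
\]
Therefore $2\sum_{j\ge2}W_j\le tq$. This gives both
\begin{equation}\label{eq:two}
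\Var Y\le t\Big(n-\frac q2\Big)\qquad\text{and, by \eqref{eq:max},}\qquad\Delta\Phi\le\frac{2q}t.
\end{equation}
Because $S$ is a critical point of $G(t,x,\cdot)$, the first derivatives of $\Phi$ are those of $G$ at fixed $S$, namely
\[
\nabla\Phi=\frac{x-\E Y}t,\qquad\partial_t\Phi=\frac{\tr S-tn-2\,\E\,U(x+Mg)}{2t^2}.
\]
Gaussian integration by parts gives $\E\langle Mg,Y\rangle=\tr(M\bar PM)=tn$, hence
\[
2\,\E\,U(x+Mg)=\E|x+Mg-Y|^2=t^2|\nabla\Phi|^2+\tr S-2tn+\Var Y.
\]
Combining the last two displays with \eqref{eq:two}, we arrive at
\[
\partial_t\Phi+\frac12|\nabla\Phi|^2=\frac{tn-\Var Y}{2t^2}\ge\frac q{4t}\ge\frac18\Delta\Phi.
\]
This is \eqref{eq:HJ} for $\sigma=\frac12$. By Lemma \ref{lem:compare}, $\gamma(2K)\ge e^{-4F}$, and $2K=K$ completes the proof of (a).

\smallskip\noindent
{\bf Step III.} Suppose now that $\langle x_s,x_{s'}\rangle\ge0$ for all $s,s'\in J$. Each vector $\nabla U(y)=y-\pi(y)$ is an outer normal to the polyhedron $K$, hence a non-negative combination of the $x_s$. So any two such vectors have a non-negative inner product. Fix $(t,x)$, let $R(g):=\nabla U(x+\sqrt t\,g)$ and write $W_j=W_j(R)$. By \eqref{eq:herm2}, $\sum_j(-1)^jW_j\ge0$. Since $3+(-1)^j\le4\cdot1_{\{j=0\}}+2j$ for all $j\ge0$, it follows that
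\begin{equation}\label{eq:poinc}
3\sum_jW_j\le4W_0+2\sum_jjW_j.
\end{equation}
Here $\sum_jW_j=2t\Phi_0$ and $W_0=t^2|\nabla\Phi_0|^2$. Moreover, with $P$ evaluated at $x+\sqrt t\,g$,
\[
\sum_jjW_j=t\,\E\|\Id-P\|^2\le t\,\E\tr(\Id-P)=t^2\Delta\Phi_0.
\]
Thus \eqref{eq:poinc} yields $\Phi_0/t\le\frac23|\nabla\Phi_0|^2+\frac13\Delta\Phi_0$. As $t\Phi_0$ solves the heat equation,
\[
\partial_t\Phi_0=\frac12\Delta\Phi_0-\frac{\Phi_0}t\ge\frac16\big(\Delta\Phi_0-4|\nabla\Phi_0|^2\big).
\]
Lemma \ref{lem:compare}, with $\sigma^2=\frac13$, now gives
\begin{equation}\label{eq:stepIII}
\P\big(x+\sqrt{t/3}\,g\in K\big)\ge e^{-4\Phi_0(t,x)},\qquad t>0,\ x\in\R^n.
\end{equation}
In particular $\gamma(\sqrt3K)\ge e^{-4D}$, which proves (b). So far we have used that $K$ is a cone only through $2K=\sqrt3K=K$. Running the same argument for $K=\{y:\langle x_t,y\rangle\le f(t)\text{ for all }t\in J\}$ yields Remark \ref{rem:barrier} (all its terms being infinite when this set is empty).

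\smallskip\noindent
{\bf Step IV.} Turning to (c), let $R:=g-\pi(g)$, so that $\E|R|^2=2D$ and $\Var R=2vD$. Note that $v>0$, since $R$ is not constant. By (b) we have $\gamma(K)>0$, so Theorem \ref{thm:caff} applies. Taking logarithms and expectations in its Jacobian identity, and integrating by parts, we find that
\[
L=\tfrac12\E|\cT(g)-g|^2+\E\big[\tr(\nabla\cT-\Id)-\log\det\nabla\cT\big].
\]
The eigenvalues of $\nabla\cT$ lie in $(0,1]$, where $\lambda-1-\log\lambda\ge\frac12(1-\lambda)^2$. So by \eqref{eq:herm2} the second term is at least $\frac12\Var(\cT(g)-g)$. Further, $\cT(g)\in K$ implies that $|\cT(g)-g|^2\ge|R|^2+|\cT(g)-\pi(g)|^2$. Hence
\[
L\ge D+\tfrac12\Var(\cT(g)-\pi(g))+\tfrac12\Var(\cT(g)-g)\ge D+\tfrac14\Var R=\Big(1+\frac v2\Big)D.
\]

For the upper bound set $\eps:=v^{1/3}\in(0,1]$ and $a:=(1-2\eps/3)^{-1/2}\,\E R$. As $(1-2\eps/3)^{-1/2}\le1+\eps$, we have $\frac12|a|^2\le(1+\eps)^2D$. Apply \eqref{eq:stepIII} at $t=\eps$ and $x=\sqrt{1-\eps}\,g'-\E R$, with $g'$ an independent copy of $g$, and average over $g'$. Since $K$ is a cone and $U(g-\E R)\le\frac12|R-\E R|^2$, Jensen's inequality gives
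\[
-\log\P(g-a\in K)\le\frac4\eps\,\E\,U(g-\E R)\le\frac{4vD}\eps=4\eps^2D.
\]
For conjugate exponents $p,p'>1$, H\"older's inequality yields
\[
\P(g-a\in K)=\E\big[1_K(g)e^{-\langle a,g\rangle-|a|^2/2}\big]\le\gamma(K)^{1/p}e^{(p'-1)|a|^2/2}.
\]
Therefore $L\le[4\eps^2p+(1+\eps)^2p']D$, and the optimal choice of $p$ gives $L\le(1+3\eps)^2D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
The function $u:=e^{-4\Psi}$ takes values in $(0,1]$, and \eqref{eq:HJ} amounts to $\partial_tu\le\frac{\sigma^2}2\Delta u$. Let $X_s$ be a Brownian motion of variance $\sigma^2$ per coordinate and unit time, started at $x$. By It\^o's formula, $u(t-s,X_s)$ is a bounded local sub-martingale on $[0,t)$, hence a sub-martingale. Thus, for $s<t$,
\[
u(t,x)\le\E\,u(t-s,X_s)\le\E\exp\Big(-\frac{4U(X_s)}{t-s}\Big).
\]
The last integrand is at most one, and on the event $\{X_t\notin K\}$ it tends to zero as $s\uparrow t$. So $u(t,x)\le\P(X_t\in K)$.
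\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
For any invertible matrix $M$, symmetric or not, \eqref{eq:G} can be rewritten as
\begin{equation}\label{eq:G2}
G(t,x,MM^{\top})=\frac{|x|^2}{2t}-\frac1t\,\E\,V(x+Mg)+\log|\det M|+\frac n2(1-\log t).
\end{equation}
This is strictly concave on the set of positive definite $M$. As $K$ contains a ball of some center $z_0$ and radius $r>0$, we have $V(y)\ge\langle y,z_0\rangle+r|y|-C$. So $\E\,V(x+Mg)$ is bounded below and grows at least linearly in $\|M\|$, and \eqref{eq:G2} tends to $-\infty$ when $\|M\|\to\infty$ or $\det M\to0$. Consequently $G(t,x,\cdot)$ has exactly one critical point $S=M^2$, which is its maximizer.

Fix $(t,x)$ and this $M$. Small symmetric matrices $B$ provide local coordinates $M(\Id+B)^2M$ near $S$, and we set
\[
\Gamma(x',B):=G\big(t,x',M(\Id+B)^2M\big).
\]
Using \eqref{eq:G2} for the matrix $M(\Id+B)$, we see that $\Gamma(x,\cdot)$ is the sum of a concave function and $\log\det(\Id+B)$. Hence, at $(x,0)$,
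\begin{equation}\label{eq:hess}
\partial_B^2\Gamma[B,B]\le-\|B\|^2.
\end{equation}
The critical point is thus non-degenerate. By the implicit function theorem and uniqueness, it is a smooth function of $(t,x)$, and so is $\Phi$. For all symmetric $B$,
\[
0=\partial_B\Gamma[B]=\tr B-\frac1t\,\E\langle Y,MBg\rangle=\tr B-\frac1t\tr(BM\bar PM),
\]
which gives $\bar P=tM^{-2}$.

Next, $\partial_i\Gamma(x,B)=t^{-1}\big(x_i-\E\,Y_i((\Id+B)g)\big)$, where $\partial_i$ is the derivative in the $i$-th coordinate of $x'$. Differentiating the density of $(\Id+B)g$ at $B=0$, we get
\[
\partial_B\partial_i\Gamma[B]=-\frac1t\tr(H_iB),\qquad H_i:=\E[Y_i(g)(gg^{\top}-\Id)].
\]
Since $\Phi(t,x')=\max_B\Gamma(x',B)$ for $x'$ near $x$, differentiating twice and using \eqref{eq:hess} results in
\[
\partial_i^2\Phi=\partial_i^2\Gamma+\frac1{t^2}\big\langle H_i,(-\partial_B^2\Gamma)^{-1}H_i\big\rangle\le\frac{1-\bar P_{ii}}t+\frac{\|H_i\|^2}{t^2}.
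\]
Summing over $i$ and recalling \eqref{eq:herm1} completes the proof of \eqref{eq:max}.
\end{proof}

\section{Proof of Theorem \ref{thm:explicit}}\label{sec:explicit}

We assume \eqref{eq:basic} throughout this section. The function $\psi$ is bounded, concave and non-decreasing, with $\psi(0)=0$ and $\psi(1)=\sqrt{\pi/2}$. For all $x>0$ and $y\ge0$,
\begin{equation}\label{eq:psi}
\max\{x\psi'(x),\,x-x^2\}\le\psi(x)\le yx+2e^{-y^2/2}.
\end{equation}
Indeed, the lower bounds follow from concavity (which gives $\psi(x)\ge\min\{x,1\}$), while $\psi(x)-yx\le\int_0^\infty(\psi'(u)-y)_+du=\int_y^\infty e^{-z^2/2}dz$.

The upper bound on $L$ comes from a shift followed by a correlation inequality, a strategy familiar from \cite{BDZ,FFN,FFM}, with the shift here supplied by the optimizer of \eqref{eq:Lambda}. For the lower bound, Theorem \ref{thm:main} leaves us with estimating $D$, which takes only a second moment computation.

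\begin{proof}[Proof of Theorem \ref{thm:explicit}]
{\bf Step I.} Splitting each cell into at most $m=m(\kappa)$ parts within which $A\ge\frac12$, we see that $\cE(\mu)\ge\frac1{2m}\sum_k\mu(Q_k)^2$ for all $\mu\ge0$. Hence bounded sets have finite capacity and, by \eqref{eq:psi},
\begin{equation}\label{eq:capLam}
\Lambda(J)\ge\sup_{\mu\ge0}\big\{\mu(J)-(2m+\tfrac12)\cE(\mu)\big\}=\frac{\Capa(J)}{8m+2}.
\end{equation}
All of $L$, $D$, $\Lambda$ and $\Capa$ are increasing limits along finite subsets, so we may take $J$ finite, and consider only the cells which meet $J$. The supremum in \eqref{eq:Lambda} is then attained at some $\mu$. Since $\psi'(0+)=\infty$, each $\mu_k:=\mu(Q_k)$ is positive. With $w_k:=\psi'(\mu_k)$, the first order conditions read
\begin{equation}\label{eq:KKT}
h_\mu(t):=\sum_sA(t,s)\mu(s)\ge w_k,\qquad t\in J\cap Q_k,
\end{equation}
with equality when $\mu(t)>0$. In that case $h_\mu(t)\ge\mu(t)>0$, so $w_k>0$ and $\mu_k=e^{-w_k^2/2}$. It also follows that $\cE(\mu)=\sum_k\mu_kw_k$, whence by \eqref{eq:psi},
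\begin{equation}\label{eq:opt}
\tfrac12\cE(\mu)\le\Lambda\le\tfrac12\cE(\mu)+2\mu(J),\qquad\mu(J)\le\sqrt{\cE(\mu)\Capa}\le\sqrt{2\Lambda\Capa}.
\end{equation}

\smallskip\noindent
{\bf Step II.} Let $h_1\ge1$ on $J$ have $\|h_1\|_\cH^2=\Capa$, and set $h:=h_\mu+(\kappa+2)h_1$. Note that $\|h_\mu\|_\cH^2=\cE(\mu)$. By the Cameron--Martin formula and the symmetry of the event $\{|Z|\le h\}$, followed by \eqref{eq:KKT} and Theorem \ref{thm:royen},
\[
e^{-L}\ge\P(|Z+h|\le h\text{ on }J)\ge e^{-\|h\|_\cH^2/2}\prod_k\P\big(\max_{J\cap Q_k}|Z|\le\kappa+w_k+2\big).
\]
By the Borell--TIS inequality, the $k$-th factor is at least $1-2e^{-2}\mu_k\ge e^{-\mu_k}$. In view of \eqref{eq:opt} we deduce that
\[
L\le\tfrac12\|h\|_\cH^2+\mu(J)\le\Big(\sqrt\Lambda+(\kappa+3)\sqrt{\Capa/2}\Big)^2.
\]
This yields the upper bound of (a) and, by \eqref{eq:capLam}, that of (b).

\smallskip\noindent
{\bf Step III.} We next construct a random test measure for \eqref{eq:U}. Let $X$ be standard normal, of density $\varphi$, and recall that $\varphi(u)\le(1+u)\P(X>u)$ for $u\ge0$. Fix $\theta\in(0,1)$ and $\zeta>0$ such that $\beta(N)<\zeta(1-\theta^2)/2$. With $p_k:=\P(X>\theta w_k)$, set
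\[
\nu(t):=\frac{\mu(t)}{p_k}1_{\{Z(t)>\theta w_k\}},\qquad t\in J\cap Q_k.
\]
As $\E[X|X>u]\ge\max\{u,\frac12\}$ for $u\ge0$,
\begin{equation}\label{eq:first}
\E\,\nu(Z)\ge\max\big\{\theta\cE(\mu),\tfrac12\mu(J)\big\}.
\end{equation}

To bound $\E\,\cE(\nu)$, consider $s\in J\cap Q_k$ and $t\in J\cap Q_l$, ordered so that $w_k\ge w_l$. Call this pair \emph{close} if $A(s,t)>\zeta(1+w_k)^{-2}$. The standard bivariate normal density of correlation $r$ satisfies $\varphi_r(u,u')\le(1-r^2)^{-1/2}e^{ruu'}\varphi(u)\varphi(u')$. So for a pair which is not close,
\[
\P(Z(s)>\theta w_k,\,Z(t)>\theta w_l)=p_kp_l+\int_0^{A(s,t)}\varphi_r(\theta w_k,\theta w_l)\,dr\le(1+2\zeta e^\zeta)p_kp_l,
\]
where we also used that $\arcsin a\le2a$. For a close pair we bound the same probability by $p_l$, getting $\E[\nu(s)\nu(t)]\le\mu(t)\mu(s)/p_k$. Now
\[
\frac{\mu_k}{p_k}\le\sqrt{2\pi}\,(1+w_k)e^{-(1-\theta^2)w_k^2/2}.
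\]
Moreover, given $t$ and an integer $j\ge0$, at most $N(\zeta(j+2)^{-2})$ cells with $w_k\in[j,j+1)$ contain a point $s$ with $A(s,t)>\zeta(1+w_k)^{-2}$. The close pairs thus contribute at most $2C_0\mu(J)$ to $\E\,\cE(\nu)$, where
\[
C_0:=\sqrt{2\pi}\sum_{j\ge0}(j+2)\,N\big(\zeta(j+2)^{-2}\big)\,e^{-(1-\theta^2)j^2/2}
\]
is finite by our choice of $\theta$ and $\zeta$. Altogether,
\begin{equation}\label{eq:second}
\E\,\cE(\nu)\le(1+2\zeta e^\zeta)\cE(\mu)+2C_0\mu(J).
\end{equation}

\smallskip\noindent
{\bf Step IV.} By \eqref{eq:U} and Theorem \ref{thm:main}, for any $\lambda>0$,
\begin{equation}\label{eq:test}
L\ge D\ge\lambda\,\E\,\nu(Z)-\frac{\lambda^2}2\,\E\,\cE(\nu).
\end{equation}
If $\beta(N)=0$, we may take $\theta$ close to one and $\zeta$ close to zero, so that $2\theta-1-2\zeta e^\zeta\ge1-\eps/2$ (where without loss of generality $\eps<1$). For $\lambda=1$ we then get from \eqref{eq:opt}--\eqref{eq:test} that
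\[
D\ge\Big(1-\frac\eps2\Big)\frac{\cE(\mu)}2-C_0\mu(J)\ge\Big(1-\frac\eps2\Big)\Lambda-(C_0+2)\sqrt{2\Lambda\Capa},
\]
which implies the lower bound of (a).

If merely $\beta(N)<\infty$, take $\theta=\frac12$ and $\zeta$ large. Writing $\Sigma:=\cE(\mu)+\mu(J)\ge\Lambda/2$, we have $\E\,\nu(Z)\ge\Sigma/4$ and $\E\,\cE(\nu)\le C\Sigma$. Taking $\lambda=1/(4C)$ in \eqref{eq:test} gives the lower bound of (b).
\end{proof}

To derive the corollary we need the following estimates on intervals.

\begin{lem}\label{lem:interval}
Let $J$ be an interval of length $\ell\ge1$, and let $I\ge1$. Then
\begin{equation}\label{eq:LamUp}
\Lambda(J)\le\Capa(J)\log I+\frac{2(\ell+2)}I.
\end{equation}
If in addition $c^{-1}I\le\int_JA(s,t)ds\le cI$ for all $t\in J$, then
\begin{equation}\label{eq:LamLow}
\Capa(J)\le\frac{8c^3\ell}I,\qquad\Lambda(J)\ge\frac{\ell\log I}{16cI}.
\end{equation}
\end{lem}

\begin{proof}
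At most $\ell+2$ cells meet $J$, so \eqref{eq:LamUp} follows from \eqref{eq:psi} with $y^2=2\log I$.

Next, split $J$ into $\lfloor\ell\rfloor\ge\ell/2$ intervals of equal length, and let $\xi$ be the random measure having a unit atom at an independent uniform point of each of them. Then
\begin{equation}\label{eq:xi}
\E\,\cE(\xi)\le\ell+\int_J\int_JA(s,t)\,ds\,dt,
\end{equation}
which under our assumption is at most $2c\ell I$. For any $\mu\ge0$ on $J$, by the Cauchy--Schwarz inequality,
\[
\frac I{2c}\,\mu(J)\le\E\,\cE(\mu,\xi)\le\sqrt{2c\ell I\,\cE(\mu)},
\]
giving the bound on the capacity. Finally, let $I>1$ and $x:=\sqrt{\log I}/(4cI)$, for which $\psi'(2x)\ge\sqrt{\log I}$. Each cell holds at most two atoms of $\xi$, so by \eqref{eq:psi}, using $x\xi$ in \eqref{eq:Lambda} and averaging,
\[
\Lambda(J)\ge\frac\ell2\,x\psi'(2x)-x^2c\ell I\ge\frac{\ell\log I}{16cI}.\qedhere
\]
\end{proof}

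\begin{proof}[Proof of Corollary \ref{cor:DM}]
(a). By Karamata's theorem $I_\rho$ is regularly varying of order $1-\alpha$, so $u/I_\rho(u)$ and $a_\rho(u)$ are regularly varying of order $\alpha>0$ (see \cite{BGT}). Consider the windows $J_u:=[u,(1+\eta)u]$. By \eqref{eq:DM}, for all $t\in J_u$,
\[
c^{-1}\big(I_\rho(\eta u/2)-\tau_0\big)\le\int_{J_u}A(s,t)ds\le2\tau_0+2cI_\rho(\eta u).
\]
Thus \eqref{eq:LamLow} gives $\Capa(J_u)\lesssim u/I_\rho(u)$ and $a_\rho(u)\lesssim\Lambda(J_u)$ as $u\to\infty$.

Since $A\ge0$ and $\psi$ is sub-additive, both $\Capa$ and $\Lambda$ are sub-additive set functions. Cover $[0,T]$ by a fixed bounded interval and the windows $J_u$ with large $u=T(1+\eta)^{-i}$, $i\ge1$. By Potter's bounds the resulting sum of capacities is dominated by a geometric series, so together with \eqref{eq:LamUp} we get
\begin{equation}\label{eq:orders}
\Capa([0,T])\lesssim\frac T{I_\rho(T)}=o(a_\rho(T)),\qquad\Lambda([0,T])=\Theta(a_\rho(T)).
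\end{equation}
Step II of the proof of Theorem \ref{thm:explicit} makes no use of $N$, hence $L([0,T])\le(1+o(1))\Lambda([0,T])$.

For the lower bound we need a counting function, although \eqref{eq:DM} says nothing about times which do not share a window. Fix any $t$, and suppose that points $s_1<\dots<s_m$ of one window lie in distinct cells and satisfy $A(s_i,t)>a$. As $|s_i-s_j|\ge|i-j|-1$, by \eqref{eq:DM} we have $A(s_i,s_j)\le C(1+|i-j|)^{-\alpha/2}$. Consequently,
\[
m^2a^2\le\Big(\E\Big[Z(t)\sum_iZ(s_i)\Big]\Big)^2\le\sum_{i,j}A(s_i,s_j)\le C'm^{2-\alpha/2},
\]
that is, $m\le C''a^{-4/\alpha}$. For fixed $\delta\in(0,1)$ the interval $[\delta T,T]$ is covered by a bounded number of windows. It therefore has the counting function $N(a)=1+C_\delta a^{-4/\alpha}$, which does not depend on $T$ and has $\beta(N)=0$. By Theorem \ref{thm:explicit}(a), the sub-additivity of $\Lambda$ and \eqref{eq:orders},
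\[
D([0,T])\ge D([\delta T,T])\ge(1-\eps)\big(\Lambda([0,T])-\Lambda([0,\delta T])\big)-o(a_\rho(T)).
\]
Further, \eqref{eq:orders} implies that $\limsup_T\Lambda([0,\delta T])/\Lambda([0,T])\le C\delta^\alpha$, with $C$ independent of $\delta$. Taking $T\to\infty$, followed by $\eps,\delta\downarrow0$, establishes \eqref{eq:equiv}.

\smallskip\noindent
(b). By Lemma \ref{lem:interval}, $\Lambda([0,T])=\Theta(T\log I(T)/I(T))$ and $\Capa([0,T])=o(\Lambda([0,T]))$. If $b$ exceeds the limit in \eqref{eq:berman}, then $A(s,t)>a$ forces $|s-t|\le\max\{\tau_b,e^{b/a}\}$ for some finite $\tau_b$. So all the intervals $[0,T]$ have a common counting function, with $\beta(N)$ at most that limit. Both conclusions now follow from Theorem \ref{thm:explicit}.

In the stationary case, $I_\rho(T/2)\le\int_0^TA(s,t)ds\le2I_\rho(T)$ for $t\in[0,T]$, and it remains to compare the two sides. Splitting $[0,2T]$ into four equal parts, by positive definiteness,
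\[
2TI_\rho(T)\le\iint_{[0,2T]^2}A\le16\iint_{[0,T/2]^2}A\le16\,TI_\rho(T/2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{ppn:sharp}]
Decreasing $\omega$, we may assume that for large $t$ it is non-decreasing and at most $\sqrt{\log t}$. For an integer $q\ge2$ let $\phi_q(x):=\sum_{m\in\Z}(1-|x-mq|)_+$. This function is positive definite, satisfies $1-|x|\le\phi_q(x)\le1$, and is the linear interpolation of the indicator of $q\Z$ in $\Z$.

We construct inductively integers $b_k$ and Lipschitz correlation functions $\rho_k\ge0$ of integer periods, starting with $b_1=2$. Given $b_k$ and $\rho_1,\dots,\rho_{k-1}$, let $\ell_k$ be an integer period of $\varrho_k:=\prod_{l<k}\rho_l$. Let $X_k$ be the continuous Gaussian field on $[0,\ell_k]\times[0,1]^2$ whose correlation between $u$ and $u'$ is
\[
\varrho_k(u_1-u_1')\,(1-|u_2-u_2'|)\,(1-|u_3-u_3'|).
\]
Each point has a neighborhood on which $X_k$ is negative with positive probability. So by compactness and Slepian's lemma, $C_k:=-\log\P(\sup X_k\le0)$ is finite. Choose an integer $p_k\ge b_k$ so large that
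\begin{equation}\label{eq:rk}
r_k:=\Big\lceil\frac{\log p_k}{\sqrt{\omega(p_k)}}\Big\rceil\quad\text{satisfies}\quad C_kr_k\le\frac{\log p_k}k,
\end{equation}
and that $[p_k,2p_k]$ contains a set $\mathcal P_k$ of $r_k$ primes. Put
\[
\rho_k(t):=\frac1{r_k}\sum_{q\in\mathcal P_k}\phi_q(t/b_k),\qquad b_{k+1}:=b_kp_k^2.
\]
With $T_k:=b_{k+1}/2$, we have for all $k\ge0$,
\begin{equation}\label{eq:tail}
\prod_{l>k}\rho_l(t)\ge1-|t|\sum_{l>k}b_l^{-1}\ge1-\frac{|t|}{T_k}.
\end{equation}
In particular $\rho:=\prod_{k\ge1}\rho_k$ is non-negative and positive definite, with $\rho(t)\ge1-|t|$. It is thus the correlation of a stationary Gaussian process $Z$ with continuous paths.

We first check the decay of $\rho$. No integer in $[1,p_k-1]$ is divisible by a prime from $\mathcal P_k$, and no integer in $[1,p_k^2]$ is divisible by two of them. So on $[b_k,b_{k+1}]$ we have $\rho\le\rho_k\le1/r_k$, with $\rho(t)=0$ unless $t\ge b_k(p_k-1)\ge p_k$. As $\log t\le3\log p_k$ on this interval, it follows that $\rho(t)\le3\sqrt{\omega(t)}/\log t$ for all large $t$, which is more than required.

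We next bound $L([0,T_k])$. Let $Z_q$, $q\in\mathcal P_k$, be independent processes of correlations $\varrho_k(t)\phi_q(t/b_k)(1-|t|/T_k)_+$. By \eqref{eq:tail} and Slepian's lemma, the persistence probability of $Z$ on $[0,T_k]$ is at least that of $r_k^{-1/2}\sum_qZ_q$, hence at least the product of those of the $Z_q$. Split $[0,T_k]$ into $q$ classes according to the value of $\lfloor t/b_k\rfloor$ modulo $q$. On each class, $Z_q(t)$ has the same law as the process
\[
X_k\big(t\bmod\ell_k,\ t/b_k-\lfloor t/b_k\rfloor,\ t/T_k\big).
\]
Another application of Slepian's lemma, together with \eqref{eq:rk}, yields
\begin{equation}\label{eq:small}
L([0,T_k])\le\sum_{q\in\mathcal P_k}qC_k\le\frac2k\,p_k\log p_k.
\end{equation}

In particular $L([0,T_k])=o(T_k)$, which forces $I_\rho(\infty)=\infty$. Indeed, otherwise by \eqref{eq:xi} there is for each $T\ge1$ a measure $\xi$ on $[0,T]$ of mass $\lfloor T\rfloor$ with $\cE(\xi)\le CT$. Then \eqref{eq:test}, for $\nu=1_{\{Z>0\}}\xi$ and small $\lambda$, would give $T\lesssim L([0,T])$.

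Finally, $I_\rho(T_k)\le\int_0^{T_k}\rho_k\le b_k(1+p_k/2)\le b_kp_k$. Since $(\log x)/x$ decreases on $[e,\infty)$, for all large $k$,
\[
a_\rho(T_k)\ge T_k\,\frac{\log(b_kp_k)}{b_kp_k}\ge\frac12\,p_k\log p_k.
\]
By \eqref{eq:small}, $L([0,T_k])/a_\rho(T_k)\le4/k$ for such $k$, completing the proof.
\end{proof}

\end{document}
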